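\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{mthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}{Hypothesis}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\mU}{\mathcal U}
\newcommand{\mV}{\mathcal V}
\newcommand{\mR}{\mathcal R}
\newcommand{\mD}{\mathcal D}
\newcommand{\mP}{\mathcal P}
\newcommand{\mO}{\mathcal O}
\newcommand{\mB}{\mathcal B}
\newcommand{\mI}{\mathcal I}
\newcommand{\mJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Marked length spectrum rigidity for generic tori\\ and resonances of high order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

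\begin{abstract}
We prove a rigidity theorem for the marked length spectrum of non-flat tori. Consider the $C^r$ metrics near a flat metric on $\T^n$, with $n\ge3$ and $r$ large but finite. We show that a generic one is determined up to isometry, within an open and dense set of these metrics, by its stable norm. It is enough to know this norm near one direction. The proof combines averaging at resonances of high order, close to a KAM torus, with a phase retrieval argument.
\end{abstract}

\section{Introduction}

Let $g$ be a Riemannian metric on $\T^n=\R^n/2\pi\Z^n$. Its marked length spectrum assigns to each free homotopy class the length of its shortest loops. These lengths determine the stable norm and Mather's function,
$$
\|\omega\|_g=\lim_{t\to\infty}\frac{d_g(0,t\omega)}{t},\qquad \beta_g(\omega)=\frac12\|\omega\|_g^2,\qquad \omega\in\R^n,
$$
where $d_g$ is the distance on the universal cover. It is a classical problem to decide which metrics can be recovered from their marked length spectrum, see \cite{BK} and \cite[Problem 3.1]{Ze}. We solve it for generic nearly flat tori of dimension at least three. We fix a metric $g_0$ with constant coefficients.

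\begin{mthm}\label{main}
Let $n\ge3$ and let $r\ge r_0(n)$ be an integer. There exist an open neighborhood $\mU$ of $g_0$ in the space of $C^r$ metrics, an open and dense set $\mV\subset\mU$, a residual set $\mR\subset\mV$, and a vector $\omega_0\ne0$ with the following property:

If $g\in\mR$, $g'\in\mV$, and $\beta_g=\beta_{g'}$ in a neighborhood of $\omega_0$, then $g$ and $g'$ are isometric.
\end{mthm}

In particular the marked length spectrum separates the isometry classes of $\mR$, and it determines each $g\in\mR$ among \emph{all} the metrics of a $C^r$ neighborhood of $g$. No symmetry or conformal assumption is made.

Some restrictions on the metrics are necessary. The stable norm of $u(x_1)|dx|^2$ depends only on the distribution of $u$. Moreover, for every $g$ and every integer $m\ge2$, the metric with coefficients $g_{ij}(mx)$ has the same stable norm as $g$, while its curvature is multiplied by $m^2$. The set $\mV$, which is explicit, rules out this kind of hidden periodicity. Our argument says nothing about $n=2$, about $r=\infty$, or about metrics far from flat.

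Most of what is known on the marked length spectrum concerns hyperbolic geodesic flows. We mention the theorems of Otal \cite{Ot} and Croke \cite{Cr} on surfaces, and the local theorem of Guillarmou and Lefeuvre \cite{GL} in higher dimension. On tori, the known results are about the flat metrics. Bangert \cite{Ba} proved that they are determined by their stable norm when $n=2$. In all dimensions they are determined by the stable norm together with the volume, by Burago and Ivanov \cite{BI}. The work closest to ours is that of Marques, Neves and Sun \cite{MNS}, who proved that a flat metric is determined by its stable norm among nearby metrics when $n\ge 3$. We know of no earlier result of this kind for a non-flat torus, even a local one.

Related inverse problems have been studied for potentials. Luo, Tran and Yu \cite{LTY} and Tran and Yu \cite{TY} use the effective Hamiltonian at all energies, and \cite{TY} obtains rigidity for potentials with three Fourier modes. Helfter \cite{He} proves that $\beta$ is locally injective on typical finite-dimensional families of analytic standard maps. The idea of reading directional averages of a potential at resonances goes back to Eskin, Ralston and Trubowitz \cite{ERT}. A geodesic flow has no high energy regime, and we use resonances of high order in its place.

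\subsection{Reduction to one invariant torus}

We set $H_g(x,p)=\frac12g^{-1}(p,p)$ and measure metrics by the norms of $g^{-1}$. Bilinear forms are identified with matrices, $\langle\cdot\rangle$ is the mean on $\T^n$, and $\partial_\omega=\omega\cdot\nabla$. Choose $\gamma>0$ so that the set
$$
\{\omega:\ 1<|\omega|<2,\quad |l\cdot\omega|\ge2\gamma|l|^{-n}\ \text{ for all } l\in\Z^n\setminus0\}
$$
has positive measure, and let $\mD$ consist of those of its points which are Lebesgue density points. We fix $s=270n$. We need the following form of the KAM theorem.

\begin{thm}[P\"oschel \cite{Po}]\label{kam}
There is an integer $\mu=\mu(n)\ge s$ such that, for each $\delta_0>0$, the following holds with some $\eps_0>0$. If $\|g^{-1}-g_0^{-1}\|_{C^\mu}\le2\eps_0$, there are functions $W(x,c)$ and $\alpha(c)$, defined for $x\in\R^n$ and $1/2<|g_0^{-1}c|<3$, such that $W-c\cdot x$ is periodic in $x$, $W(0,c)=0$,
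$$
\|W-c\cdot x\|_{C^s}+\|\alpha-H_{g_0}\|_{C^s}\le\delta_0,
$$
and
\begin{equation}\label{HJ}
H_g(x,\partial_xW(x,c))=\alpha(c)\quad\text{whenever }\partial\alpha(c)\in\mD .
\end{equation}
If $g$ is $C^\infty$, then so is $\partial_cW(\cdot,c)$ for these values of $c$.
\end{thm}

We fix a small $\delta_0$ and set $r_0=1+\max(\mu,20s)$. The set $\mU$ consists of the $C^r$ metrics with $\|g^{-1}-g_0^{-1}\|_{C^\mu}<\eps_0$.

Let $\omega=\partial\alpha(c)\in\mD$. The map $\theta=\partial_cW(\cdot,c)$ is a diffeomorphism of $\T^n$, which we use as a coordinate. We denote by $A(\theta)$ the matrix of $g^{-1}$ in this coordinate, and set
$$
\sigma=-\partial_c^2W(\cdot,c),\qquad \bar A=\partial^2\alpha(c),\qquad V=\omega^\perp .
$$
Since $c$ is a density point, (\ref{HJ}) can be differentiated in $c$, up to the order $s-1$. The first derivative says that $g^{-1}\partial_xW$ is the constant vector field $\omega$ in the coordinate $\theta$. Hence $\partial_\omega W=2\alpha(c)$, and the periodic function $W-c\cdot\theta$ is constant. Together with the next two derivatives, this gives
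\begin{gather}
Ac=\omega,\qquad \partial_\omega\sigma=A-\bar A,\qquad \bar A=\langle A\rangle,\qquad \sigma c=0,\label{id2}\\
\partial_\omega\big(\partial^3_cW(z,z,z)\big)=\partial^3\alpha(z,z,z)+3A\big(z,\nabla(\sigma(z,z))\big).\label{id3}
\end{gather}
Note that $\R^n=V\oplus\R c$. The objects attached to a second metric $g'$ carry a prime.

We will use the elementary inequalities
\begin{equation}\label{ineq}
[p]\cdot\nu-\max_xH_g(x,p(x))\ \le\ \beta_g(\nu)\ \le\ \liminf_{t\to\infty}\frac1t\int_0^t\frac12|\dot x|_g^2 .
\end{equation}
They hold for each closed one-form $p$, of class $[p]$, and each curve $x(t)=t\nu+O(1)$.

\begin{lem}\label{basic}
Let $\omega\in\mD$, and consider metrics as in Theorem \ref{kam}.
\begin{enumerate}
\item If $\beta_g=\beta_{g'}$ near $\omega$, then $c$, $\bar A$ and $\partial^3\alpha(c)$ are the same for $g$ and $g'$.
\item The relation $Ac=\omega$ characterizes the pair $(\theta,c)$, when $\theta$ is required to be a diffeomorphism homotopic to the identity and fixing $0$.
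\item The data $(c,\bar A,\theta,\sigma)$ depend continuously on $g$, from $C^0$ to $C^{s-3}$.
\end{enumerate}
\end{lem}

\begin{proof}
If $Ac=\omega$, then (\ref{ineq}), applied to $p=c\cdot d\theta$ and to a straight line in $\theta$, gives $\beta_g(\omega)=\frac12c\cdot\omega$. So $\beta_g$ agrees on $\mD$ with the local Legendre transform of $\alpha$. The first point follows, because $\omega$ is a density point.

Given a second pair $(\tilde\theta,\tilde c)$, the mean of $\frac12|\dot x-g^{-1}p|_g^2$ along a line $\tilde\theta=t\omega$ is $\frac12\tilde c\cdot\omega-c\cdot\omega+\frac12c\cdot\omega=0$. This line is equidistributed, hence the vector fields $\omega$ of the two coordinates coincide. Then $\tilde\theta-\theta$ is invariant under their flow, so it vanishes. The last point follows from this uniqueness, from (\ref{id2}), and from the uniform $C^s$ bounds.
\end{proof}

\subsection{Resonant invariants}

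Let $\mP$ be the set of triples $P=(\omega,\xi,\eta)$, where $\omega\in\mD$ and $\xi,\eta\in\omega^\perp$ are linearly independent. It is not empty because $n\ge3$. Given $P$ and $g$, we set
\begin{equation}\label{defphi}
\rho=\frac{\sigma(\xi,\xi)}{\bar A(\xi,\xi)},\qquad T(\theta)=\theta+\rho(\theta)\omega,\qquad \Phi\circ T=\sigma\xi-\rho\bar A\xi,\qquad \varphi=\Phi\cdot\eta .
\end{equation}
Here $T$ is a diffeomorphism of $\T^n$ close to the identity. We denote by $z_l$ the Fourier coefficients of the real function $\varphi=\varphi_P$. They are continuous in $g$ and in $P$.

We say that $g$ is \emph{reduced at $P$} if there is no $j\ge2$ for which $\varphi$ is invariant under the translations of $\frac{2\pi}{j}\Z^n$. Equivalently, $z_l\neq0$ on some finite set $S\subset\Z^n$ which is contained in no $j\Z^n$, $j\ge2$. This condition is open in $g$ and in $P$.

The first step, which occupies Sections \ref{sec:nf} and \ref{sec:probe}, is the following.

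\begin{thm}\label{inv}
For each $P=(\omega,\xi,\eta)\in\mP$ there is a residual set of $g\in\mU$ with the following property. If $g'\in\mU$ is reduced at $P$ and $\beta_g=\beta_{g'}$ near $\omega$, then
\begin{equation}\label{triple}
|z'_l|=|z_l|,\qquad \im\big(z'_lz'_m\overline{z'_{l+m}}\big)=\im\big(z_lz_m\overline{z_{l+m}}\big)
\end{equation}
for all linearly independent $l,m\in\Z^n$.
\end{thm}

Let us explain where $\varphi$ comes from. Add to $g$ a small wave of large frequency $k\approx K\xi$ and of envelope $U$. It opens the resonances $(k+l)\cdot\nu=0$, whose strengths can be read from $\beta$. When $\nu$ moves along them by a distance of order $\lambda/K$, these strengths are the moduli of the Fourier coefficients of $Ue^{i\lambda\varphi}$. A metric with the same $\beta$ must contain a wave of its own, and a single envelope has to fit all the values of $\lambda$.

The second step, carried out in Section \ref{sec:rec}, is geometric.

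\begin{thm}\label{rec}
For each $P_0=(\omega_0,\xi_0,\eta_0)\in\mP$ there is a residual set of $g\in\mU$ with the following property. Let $g'\in\mU$ satisfy $\beta_g=\beta_{g'}$ near $\omega_0$. If, for each $P\in\mP$ near $P_0$, the function $\varphi'_P$ is a translate of $\varphi_P$ up to an additive constant, then $g$ and $g'$ are isometric.
\end{thm}

To pass from one statement to the other we need a generic assumption.

\begin{hyp}\label{H}
The coefficients $z_l$, $l\ne0$, do not vanish. Their arguments, one for each pair $\pm l$, and the number $\pi$ are linearly independent over $\mathbb Q$.
\end{hyp}

\begin{lem}\label{gen}
For each $P$, Hypothesis \ref{H} holds on a residual subset of $\mU$.
\end{lem}

\begin{proof}
Smooth metrics are dense in $\mU$, and for them $\theta$ and $\sigma$ are smooth. Let $\psi$ be a small smooth field of symmetric matrices with $\psi c=0$ and $\psi(0)=0$. By Lemma \ref{basic} and (\ref{id2}),
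\begin{equation}\label{pert}
\text{the metric defined by }A+\partial_\omega\psi\text{ has the data }(c,\bar A,\theta,\sigma+\psi).
\end{equation}
Take $\psi=(u\circ T)M$, where $u(0)=0$ and the constant matrix $M$ satisfies $Mc=0$, $M(\xi,\xi)=0$, $M(\xi,\eta)=1$. This leaves $T$ unchanged and replaces $\varphi$ by $\varphi+u$. So each of the countably many open conditions of Hypothesis \ref{H} is dense.
\end{proof}

\subsection{Derivation of Theorem \ref{main} from Theorems \ref{inv} and \ref{rec}}

Fix $P_0\in\mP$ and a countable dense set $\mP_0\subset\mP$ containing it. Let $\mV$ be the set of metrics of $\mU$ which are reduced at $P_0$. It is open, and it is dense by Lemma \ref{gen}. Let $\mR\subset\mV$ be the residual set on which Theorem \ref{rec} holds at $P_0$, and on which Theorem \ref{inv} and Hypothesis \ref{H} hold at each point of $\mP_0$.

Take $g\in\mR$ and $g'\in\mV$ with $\beta_g=\beta_{g'}$ near $\omega_0$. For $P\in\mP_0$ near $P_0$, the metric $g'$ is reduced at $P$, so (\ref{triple}) holds. By Lemma \ref{phase}, there are $a\in\T^n$ and $b\in\R$ such that
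$$
\varphi'_P(\vartheta)=\varphi_P(\vartheta+a)+b\qquad\text{or}\qquad \varphi'_P(\vartheta)=-\varphi_P(-\vartheta+a)+b .
$$
Each alternative is a closed condition on $P$, and by the same lemma they do not both hold at $P_0$. Hence one of them holds for all $P\in\mP$ near $P_0$.

The pull-back of $g'$ by $x\mapsto-x$ belongs to $\mU$ and has the same $\beta$. Its generating function is $-W'(-x,c)$, so its function $\varphi$ is $-\varphi'(-\vartheta)$. We can therefore assume that the first alternative holds, and Theorem \ref{rec} applies. \qed

\section{Normal forms near a resonance}\label{sec:nf}

We show here how to read an averaged perturbation from $\beta$. We fix $\omega\in\mD$. The other data depend on a large integer $K$, while the constants do not. We set $\Lambda=K^{0.9}$. We denote by $S_\Lambda$ the convolution, at scale $1/\Lambda$, with a kernel whose Fourier transform is smooth, compactly supported, and equal to $1$ near $0$. Thus
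$$
\|u-S_\Lambda u\|_{C^j}\le C\Lambda^{j-m}\|u\|_{C^m}\ \ (j\le m),\qquad
\|S_\Lambda u\|_{C^j}\le C\Lambda^{j-m}\|u\|_{C^m}\ \ (j\ge m).
$$

We consider $q\in\Z^n\setminus0$ such that the nonzero points of $\Z^n\cap\R q$ have length at least $K^{0.98}$, and a frequency $\omega_K$ such that
\begin{equation}\label{res}
q\cdot\omega_K=0,\qquad |\omega_K-\omega|\le C/K,\qquad |l\cdot\omega_K|\ge\gamma|l|^{-7n}\ \text{ for } l\in\Z^n\setminus\R q .
\end{equation}
With $v=K^{-0.3r}q/|q|$, we form the fourth difference
$$
D_K(\beta)=-\frac16\sum_{i=-2}^2(-1)^i\binom{4}{i+2}\beta(\omega_K+iv).
$$
We also consider a metric $\tilde g$ of the form $\tilde g^{-1}=g_\flat^{-1}+h$, where $g_\flat$ is smooth and satisfies the hypothesis of Theorem \ref{kam}, and where
\begin{equation}\label{split}
\|g_\flat^{-1}\|_{C^j}\le C_j\Lambda^j\quad(j\ge0),\qquad \|h\|_{C^j}\le C\Lambda^{j-r}\quad(0\le j\le r).
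\end{equation}
The data of $g_\flat$ at the frequency $\omega$ carry the index $\flat$.

\begin{prop}\label{nf}
There are a diffeomorphism $\Theta$ of $\T^n$ and a closed one-form $p$ such that the following holds, with $f=\frac12h(p,p)\circ\Theta^{-1}$.
\begin{enumerate}
\item In the $C^2$ norm,
$$
\Theta=\theta_\flat-\sigma_\flat\bar A_\flat^{-1}(\omega_K-\omega)+O(K^{-2}),\qquad p=c_\flat\cdot d\theta_\flat+O(K^{-1}).
$$
\item We have $\|f\|_{C^r}\le C$. For each fixed $\xi\in\R^n$, with $w=(D\Theta)^{-1}\xi$,
$$
(\partial_\xi^rf)\circ\Theta=\tfrac12\big(D^rh(w,\dots,w)\big)(p,p)+O(\Lambda^{-1}).
$$
\item If $Z$ is the sum of the terms of the Fourier series of $f$ with frequency in $\R q\setminus0$, then
$$
D_K(\beta_{\tilde g})=\max Z+o(K^{-r}).
$$
\end{enumerate}
\end{prop}

\subsection{Approximate tori}

A \emph{chart} is a pair $(\Theta,p)$ formed by a diffeomorphism close to the identity and a closed one-form. Given a chart and a frequency $\nu$ with $|\nu-\omega_K|\le K^{-s}$, we write, in the coordinate $\Theta$,
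\begin{equation}\label{chart}
H_{g_\flat}(p+y)=E+e_0+(\nu+e_1)\cdot y+\tfrac12Q(y,y),\qquad\langle e_0\rangle=0 .
\end{equation}
We want charts, depending smoothly on $\nu$, with very small errors $e_0,e_1$. For a function of $(x,\nu)$, the notation $u=\mO(\delta)$ means that $|D_x^jD_\nu^iu|\le C_{ij}\delta\Lambda^jK^{si}$ for all $i,j$.

We start with the chart $(\partial_cW_\flat,\partial_xW_\flat)$ at the point $c_K$ where $\partial\alpha_\flat(c_K)=\omega_K$, and apply $S_\Lambda$ to its periodic parts. The defect in (\ref{HJ}) vanishes to order $s-1$ at $c_\flat$, and $|c_K-c_\flat|\le C/K$. So the errors are $O(\Lambda^{2-s})$ in $C^0$. They are $O(\Lambda^j)$ in $C^j$ for all $j$. By interpolation they are $\mO(\Lambda^{1-s/2})$, hence $\mO(K^{-90n})$.

We now apply Kolmogorov's step \cite{Ko} finitely many times. In the current coordinate, set
$$
\mI u=\sum_{0<|l|\le K^{0.95}}\frac{\hat u(l)}{i\,l\cdot\nu}\,e^{il\cdot\Theta}.
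$$
None of these $l$ lies on $\R q$, so $|l\cdot\nu|\ge\frac\gamma2|l|^{-7n}$. If $u=\mO(\delta)$, then $\mI u=\mO(K^{8n}\delta)$. Moreover $\partial_\nu\mI u=u-\langle u\rangle+\mO(K^{-N})$ for every $N$, because $K^{0.95}/\Lambda$ is a positive power of $K$; here $\partial_\nu=\nu\cdot\nabla$.

Assume that $e_0,e_1=\mO(\delta)$, with $\delta\le K^{-90n}$ a fixed power of $K$. We set
$$
y=y_0-d(\mI e_0),\qquad X=-\mI(e_1+Qy),
$$
where the constant $y_0$ is chosen so that $\langle e_1+Qy\rangle=0$. Then $y=\mO(K^{9n}\delta)$ and $X,DX=\mO(K^{18n}\delta)$. In the chart $(\Theta+X,p+y)$ the errors are
$$
e_1\cdot y+\tfrac12Q(y,y)\qquad\text{and}\qquad DX\,(e_1+Qy),
$$
up to the mean of the first one and to terms $\mO(K^{-N})$. They are $\mO(K^{27n}\delta^2)$, hence $\mO(\delta^{3/2})$. The classes $\mO(\cdot)$ are the same in $x$ and in all these coordinates, since $X=\mO(\Lambda^{-1})$.

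After a number of steps depending only on $r$, we obtain charts $(\Theta_\nu,p_\nu)$ with $|e_0|+|e_1|\le K^{-2r}$. They differ from the initial chart by $\mO(K^{-72n})$. In particular,
\begin{equation}\label{bounds}
\|D\Theta_\nu\|_{C^j}+\|p_\nu\|_{C^j}\le C_j\Lambda^{j-1}\qquad(j\ge1).
\end{equation}
We take for $(\Theta,p)$ the chart at $\nu=\omega_K$. The first point of the proposition is then Taylor's formula for $W_\flat$ at $c_\flat$.

Let $f_\nu=\frac12h(p_\nu,p_\nu)\circ\Theta_\nu^{-1}$. In a derivative of order $j\le r$ of $f_\nu$, a term where $h$ is differentiated $i<j$ times is $O(\Lambda^{i-r}\Lambda^{j-i-1})$, by (\ref{split}) and (\ref{bounds}). This proves the second point, and also the bound $\|f_\nu\|_{C^j}\le C\Lambda^{j-r}$.

\subsection{Averaging}

At a resonance, the minimal action is governed by the maximum of the averaged perturbation. We prove this by the two-sided comparison used by Bernard, Kaloshin and Zhang \cite[Section 4.1]{BKZ}. In the chart $(\Theta_\nu,p_\nu)$ we have
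$$
H_{\tilde g}(p_\nu+y)=E_\nu+f_\nu+e_0+(\nu+e)\cdot y+\tfrac12\tilde Q(y,y),\qquad |e|\le CK^{-0.9r},
$$
with $\tilde Q$ and $\tilde Q^{-1}$ bounded. Let $\nu=\omega_K+iv$, $|i|\le2$. Set $Z_\nu=Z$ if $i=0$, and $Z_\nu=0$ otherwise. By (\ref{res}), we have $|l\cdot\nu|\ge|v|$ for $0<|l|\le K^2$, except when $i=0$ and $l\in\R q$. Solving the cohomological equation for these modes, we get
$$
f_\nu=\langle f_\nu\rangle+Z_\nu-\partial_\nu\chi+O(K^{-2r+2n}),\qquad
|d\chi|\le\frac{C\|f_\nu\|_{C^{n+2}}}{|v|}\le CK^{-0.6r+n+2}.
$$
We apply the first inequality of (\ref{ineq}) to $p_\nu+d\chi$. We apply the second one to the straight line of velocity $\nu$ through a maximum of $Z_\nu$. On this line $Z_\nu$ is constant, and the Lagrangian equals $p_\nu\cdot\nu-E_\nu-f_\nu-e_0+O(|e|^2)$. The two inequalities give
$$
\beta_{\tilde g}(\nu)=F(\nu)-\max Z_\nu+O(K^{-1.2r+2n+4}),\qquad F(\nu)=[p_\nu]\cdot\nu-E_\nu-\langle f_\nu\rangle .
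$$
Since $\langle f_\nu\rangle$ is the mean in $x$ of $\frac12h(p_\nu,p_\nu)\det D\Theta_\nu$, the fourth derivatives of $F$ are $O(K^{4s})$. Hence $D_K(F)=O(K^{-1.2r+4s})$. As $r>20s$, Proposition \ref{nf} is proved. \qed

\section{High frequency perturbations}\label{sec:probe}

In this section we prove Theorem \ref{inv}. We fix $P=(\omega,\xi,\eta)$ and two linearly independent vectors $l_1,l_2\in\Z^n$, and set $\Gamma=\{0,l_1,l_1+l_2\}$. Let $k=k(K)$ be given by Lemma \ref{prim}. We restrict $K$ to a sequence along which $k\cdot\omega$ has a limit $\kappa$.

Given a smooth $g\in\mU$, a trigonometric polynomial $U$ and $\eps>0$, we define $g_K$ by
\begin{equation}\label{probe}
g_K^{-1}=\Big(1+\frac{4\eps K^{-r}}{c\cdot\omega}\,\det DT\ \re\big(U(T)e^{ik\cdot T}\big)\Big)g^{-1},
\end{equation}
where $T$ and $DT$ are evaluated at $\theta(x)$. We have $\|g_K^{-1}-g^{-1}\|_{C^j}\le C\eps K^{j-r}$ for $j\le r$.

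\subsection{Transport along the resonances}

\begin{prop}\label{transport}
Let $g'_K\in\mU$ be bounded in $C^r$ and converge in $C^{r-1}$ to a metric $g'$ which is reduced at $P$. Assume that $|\beta_{g'_K}-\beta_{g_K}|\le CK^{-2r}$ on a fixed ball centered at $\omega$. Then there is a trigonometric polynomial $U'$, whose spectrum is contained in that of $U$, such that
\begin{equation}\label{moduli}
\big|\widehat{U'e^{i\lambda\varphi'}}(l)\big|=\big|\widehat{Ue^{i\lambda\varphi}}(l)\big|\qquad\text{for all } l\in\Gamma,\ \lambda\in\R .
\end{equation}
\end{prop}

\begin{proof}
In the limit $\beta_g=\beta_{g'}$ near $\omega$, so $g$ and $g'$ have the same $c$ and $\bar A$. Fix an integer $j\ge1$, $l\in\Z^n$ and $\lambda\in\R$, and set
$$
q=jk+l,\qquad J=\lambda\eta-\frac{\lambda\bar A(\xi,\eta)+\kappa+l\cdot\omega/j}{\bar A(\xi,\xi)}\,\xi .
$$
Then $q\cdot(\omega+\bar AJ/K)\to0$, so $\omega+\bar AJ/K$ is at distance $o(1/K)$ from $q^\perp$. By Lemma \ref{prim}, the nonzero lattice points of $\R q$ have length at least $K^{0.98}$. Lemma \ref{freq} provides $\omega_K$ satisfying (\ref{res}) and $K(\omega_K-\omega)\to\bar AJ$. We apply Proposition \ref{nf} twice, with these $q$ and $\omega_K$. By (\ref{defphi}), we have
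\begin{equation}\label{key}
l\cdot\theta-j\sigma(\xi,J)=j\kappa\rho+l\cdot T-j\lambda\,\varphi\circ T,
\end{equation}
and the same identity holds for $g'$.

\emph{The metric $g_K$.} We take $g_\flat=g$. The first point of Proposition \ref{nf} and (\ref{key}) give
$$
q\cdot\Theta/j=k\cdot T+l\cdot T/j-\lambda\,\varphi\circ T+o(1),
$$
and show that $k\cdot(T-\Theta)$ is bounded in $C^2$. Hence $f=2\eps K^{-r}\re(U_Ke^{ik\cdot\Theta})$, where
$$
U_K=\frac{g^{-1}(p,p)}{c\cdot\omega}\,\det DT\ U(T)\,e^{ik\cdot(T-\Theta)}
$$
is bounded in $C^2$ as a function of $\Theta$. The first factor tends to $1$. The lattice points $m\ne q/j$ of $\R q$ are at distance at least $K^{0.98}/j$ from $q/j=k+l/j$ and from each other. So the sum of $|\hat U_K(m-k)|$ over these points tends to $0$. If $l\in j\Z^n$, the change of variable $\vartheta=T(\theta)$ shows that $\hat U_K(l/j)\to\widehat{Ue^{i\lambda\varphi}}(l/j)$. We conclude that
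\begin{equation}\label{depth}
K^rD_K(\beta_{g_K})\longrightarrow 2\eps\big|\widehat{Ue^{i\lambda\varphi}}(l/j)\big|,
\end{equation}
where the right-hand side is read as $0$ if $l\notin j\Z^n$.

\emph{The metric $g_K'$.} We take $g_\flat^{-1}=S_\Lambda(g_K'^{-1})$. Then (\ref{split}) holds, and the data of $g_\flat$ converge to those of $g'$ by Lemma \ref{basic}. We denote by $f'$ and $Z'$ the functions given by Proposition \ref{nf}. This time
$$
q\cdot\Theta=j(k\cdot\theta_\flat+\kappa\rho')+l\cdot T'-j\lambda\,\varphi'\circ T'+o(1).
$$
Moreover $(\partial_\xi^rf')\circ\Theta=G_K+o(1)$, where
$$
G_K=\tfrac12\big(D^rh(w',\dots,w')\big)(p',p'),\qquad w'=(D\theta')^{-1}\xi,\quad p'=c\cdot d\theta' .
$$
The functions
$$
\frac{G_K\,e^{-ij(k\cdot\theta_\flat+\kappa\rho')}}{\eps\,(j|\xi|^2)^r\det DT'}
$$
are bounded, and they depend neither on $l$ nor on $\lambda$. We view them as functions of $\vartheta=T'(\theta'(x))$. Along a subsequence they have a weak-$*$ limit $U'_j\in L^\infty$ for every $j$. Since $(iq\cdot\xi)^r\hat f'(q)$ is the Fourier coefficient of $\partial_\xi^rf'$ at $q$, we obtain
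\begin{equation}\label{coef}
K^r|\hat f'(q)|\longrightarrow\eps\big|\widehat{U_j'e^{ij\lambda\varphi'}}(l)\big| .
\end{equation}
This computation is valid for any $\omega_K$ satisfying (\ref{res}) and $K(\omega_K-\omega)\to\bar AJ$.

\emph{Comparison.} By assumption, $K^r\max Z'$ has the limit (\ref{depth}). The function $\max Z'-Z'$ is non-negative, with mean $\max Z'$, so $|\hat f'(q)|\le\max Z'$. Therefore
$$
\big|\widehat{U_j'e^{ij\lambda\varphi'}}(l)\big|\le2\big|\widehat{Ue^{i\lambda\varphi}}(l/j)\big|\qquad\text{for all } j,l,\lambda .
$$
Taking $\lambda=0$, we see that $U_j'$ is a trigonometric polynomial, and that the spectrum of $U':=U_1'$ is contained in that of $U$. For every $\lambda$, the function $U_j'e^{ij\lambda\varphi'}$ is invariant under $\frac{2\pi}j\Z^n$. So are $U_j'$ and $U_j'\varphi'$. If $U_j'\ne0$, then $\varphi'$ is invariant as well. Since $g'$ is reduced, we conclude that $U_j'=0$ for $j\ge2$.

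Finally take $j=1$ and $l\in\Gamma$. Then $q$ is primitive, and the frequencies of $Z'$ are $\pm mq$, $m\ge1$. The pair $(m,ml)$ gives the same $J$ as $(1,l)$, so (\ref{coef}) shows that $K^r\hat f'(mq)\to0$ for $m\ge2$. We also have $K^r|\hat f'(mq)|\le Cm^{-r}$. Hence $K^r\max Z'\to2\eps|\widehat{U'e^{i\lambda\varphi'}}(l)|$, and (\ref{moduli}) follows from (\ref{depth}).
\end{proof}

\subsection{Proof of Theorem \ref{inv}}

Let $N\ge1$ be an integer, and let $S\subset\Z^n$ be a finite set contained in no $j\Z^n$, $j\ge2$. We call $g'\in\mU$ a \emph{companion} of $g\in\mU$ if $\|g'^{-1}\|_{C^r}\le N$, if $|z'_l|\ge1/N$ on $S$, and if $\beta_g=\beta_{g'}$ on the ball $B(\omega,1/N)$. We consider two sets:
\begin{itemize}
\item $\mB_1$ is the set of $g$ having a companion with $\big||z'_{l_1}|-|z_{l_1}|\big|\ge1/N$.
\item $\mB_2$ is the set of $g$ having a companion with $|z_l'|=|z_l|$ for all $l\neq0$, and for which the two imaginary parts in (\ref{triple}), at $(l_1,l_2)$, differ by at least $1/N$.
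\end{itemize}
There are countably many choices of $(l_1,l_2,N,S)$, so it is enough to prove that $\mB_1$ and $\mB_2$ are nowhere dense.

Suppose that one of them, $\mB$, is dense in a non-empty open subset of $\mU$. Choose a smooth $g$ in this subset, and define $g_K$ by (\ref{probe}), with $U$ specified below. If $\eps$ is small, all the $g_K$ belong to the subset. We can then pick metrics of $\mB$ at $C^r$ distance at most $K^{-2r}$ from $g_K$. They converge to $g$ in $C^{r-1}$. Their companions $g'_K$ converge in $C^{r-1}$, along a subsequence, to a metric $g'$ which is reduced at $P$. So Proposition \ref{transport} applies. By continuity, the pair $(g,g')$ satisfies the conditions on $z_l,z'_l$ which define $\mB$.

If $\mB=\mB_1$, take $U=1$. Then $U'$ is a constant, of modulus $1$ by (\ref{moduli}) at $l=0$, $\lambda=0$. The first order in $\lambda$ of (\ref{moduli}) at $l_1$ gives $|z'_{l_1}|=|z_{l_1}|$, a contradiction.

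If $\mB=\mB_2$, take $U=1+ue^{il_1\cdot\vartheta}$, with $|u|=1$ and $u|z_{l_1}|=iz_{l_1}$. We have $|z_l'|=|z_l|$ for $l\ne0$. In particular $z_{l_1}\ne0$, since otherwise both triple products would vanish. By (\ref{moduli}) at $\lambda=0$, we have $U'=1+u'e^{il_1\cdot\vartheta}$ with $|u'|=1$, up to a factor of modulus one. Now
\begin{align*}
\big|\widehat{Ue^{i\lambda\varphi}}(l_1)\big|^2&=1+2\lambda\re(iz_{l_1}\bar u)+O(\lambda^2),\\
\big|\widehat{Ue^{i\lambda\varphi}}(l_1+l_2)\big|^2&=\lambda^2|z_{l_1+l_2}+uz_{l_2}|^2+O(\lambda^3),
\end{align*}
and likewise with primes. The first line gives $\re(iz'_{l_1}\bar u')=|z_{l_1}|=|z_{l_1}'|$, hence $u'=iz'_{l_1}/|z_{l_1}'|$. The second line then gives
$$
\re\big(iz'_{l_1}z'_{l_2}\overline{z'_{l_1+l_2}}\big)=\re\big(iz_{l_1}z_{l_2}\overline{z_{l_1+l_2}}\big),
$$
which is again a contradiction. \qed

\section{Nondegeneracy and reconstruction of the metric}\label{sec:rec}

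In this section we prove Theorem \ref{rec}. There are two difficulties. The translation relating $\varphi'_P$ to $\varphi_P$ may depend on $P$. Also, the functions $\varphi_P$ at a given $\omega$ do not see a reparametrization of the lines $\theta+t\omega$. We deal with both by differentiating in $P$, which leads to overdetermined equations on $\sigma$.

\subsection{Two overdetermined systems}

In the next lemma $\omega\in\mD$ is fixed, and $\sigma$, $A$, $\bar A$ are restricted to $V\times V$.

\begin{lem}\label{over}
The following two statements hold for an open and dense set of $g\in\mU$.
\begin{enumerate}
\item Let $\xi\ne0$ and $\eta$ belong to $V$, let $a_1,a_2,b_2\in\R^n$, and let $t_1$ be a function on $\T^n$. Set $M=a_1\cdot\nabla\sigma+t_1A$ and $Y=a_1+t_1\omega$. Assume that $M(\xi,\xi)$ is constant and that, at each point,
\begin{equation}\label{sys1}
\big(\nabla^2\sigma(Y,Y)+a_2\cdot\nabla\sigma\big)(\xi,e)+2M(\eta,e)+b_2\cdot e=0
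\end{equation}
for all $e\in V$ with $A(\xi,e)=0$. Then $M$ is constant.
\item Let $L:V\to\R^n$ be linear, let $B$ be a trilinear form on $V$, and let $f:\T^n\to V^*$ be $C^1$. Assume that the trilinear form
$$
\mathsf C(J,\cdot,\cdot)=f(J)A+LJ\cdot\nabla\sigma+B(J,\cdot,\cdot)
$$
is symmetric and that, at each point, $(\partial_\omega\mathsf C)(z,z,z)=0$ for all $z\in V\otimes\C$ with $A(z,z)=0$. Then $\mathsf C$ is constant.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mJ$ be the vector space of the possible jets $(\nabla\sigma,\nabla^2\sigma)$ at a point. Consider a semi-algebraic family $(E_\zeta)_{\zeta\in\R^d}$ of subsets of $\mJ$ with empty interior. We claim that, for an open and dense set of $g$, no $E_\zeta$ contains the jets of $\sigma$ at all points. Indeed $\bigcup_\zeta E_\zeta^{d+1}$ is semi-algebraic of dimension less than $(d+1)\dim\mJ$, so its closure is nowhere dense in $\mJ^{d+1}$. The jets of $\sigma$ at $d+1$ fixed distinct nonzero points depend continuously on $g$. By (\ref{pert}) they can be moved freely near each smooth $g$. This proves the claim.

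For the first statement, the parameter $\zeta$ consists of $\bar A,\xi,\eta,a_1,a_2,b_2$ and the constant $M(\xi,\xi)$. These parameters and $\nabla\sigma$ determine $A=\bar A+\partial_\omega\sigma$, then $t_1$, $M$ and $Y$. Let $E_\zeta$ be the set of jets for which $A>0$, $Y\ne0$, and (\ref{sys1}) holds. Since $\dim V\ge2$ we can take $e\neq0$, and (\ref{sys1}) is then a nontrivial affine condition on $\nabla^2\sigma$. So $E_\zeta$ has empty interior. By the claim, $Y$ vanishes at some point. If $t_0$ is the value of $t_1$ there, then $a_1=-t_0\omega$ and $M=(t_1-t_0)A+t_0\bar A$. As $M(\xi,\xi)$ is constant, $t_1\equiv t_0$ and $M=t_0\bar A$.

For the second statement, note that $f\otimes A$ is symmetric only if $f=0$. Indeed, symmetry gives $f(J)A(J_1,J_1)=f(J_1)A(J,J_1)$, and we can take $J_1\ne0$ with $A(J,J_1)=0$. So $f$ is determined, through the symmetry of $\mathsf C$, by $\nabla\sigma$ and the parameter $\zeta=(\bar A,L,B)$. Set $Y(J)=f(J)\omega+LJ$. The assumption on $\partial_\omega\mathsf C$ reads
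\begin{equation}\label{sys2}
\big(Y(z)\cdot\nabla A\big)(z,z)=0\qquad\text{whenever }A(z,z)=0 .
\end{equation}
Let $E_\zeta$ be the set of jets for which $A>0$ and there is an $f$ making $\mathsf C$ symmetric, with $Y\neq0$ and (\ref{sys2}). The null vectors of $A$ span $V\otimes\C$, so $Y(z)\ne0$ for one of them. Then (\ref{sys2}) is a nontrivial linear condition on $\nabla A=\nabla^2\sigma(\omega,\cdot)$, and $E_\zeta$ has empty interior.

By the claim, $Y$ vanishes at some point. If $f_0$ is the value of $f$ there, then $LJ=-f_0(J)\omega$ and
$$
\mathsf C=(f-f_0)\otimes A+\big(f_0\otimes\bar A+B\big).
$$
The constant term is symmetric, being the value of $\mathsf C$ at that point. So $(f-f_0)\otimes A$ is symmetric everywhere, and $f\equiv f_0$.
\end{proof}

We now define the residual set of Theorem \ref{rec}. Fix a countable dense set $\mD_0\subset\mD$ containing $\omega_0$. We require Lemma \ref{over} at each point of $\mD_0$, and Hypothesis \ref{H} at $P_0$. We also require that the covector $c_0$ associated to $\omega_0$ be parallel to no nonzero integer vector. This is a countable family of open conditions. They are dense: for smooth $g$, adding a constant symmetric matrix $G$ to $A^{-1}$ replaces $c_0$ by $c_0+G\omega_0$, by Lemma \ref{basic}.

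Let $g$ be in this set, and let $g'$ be as in the theorem. The two metrics have the same $c$, $\bar A$ and $\partial^3\alpha$ at each $\omega\in\mD$ near $\omega_0$. For $P$ near $P_0$ we have $\varphi'_P=\varphi_P(\cdot+a)+\text{const}$. Denoting by $\mathbf e_i$ the standard basis, we get
\begin{equation}\label{transl}
e^{il\cdot a}=\frac{z'_l}{z_l}=\frac{\hat\Phi'(l)\cdot\eta}{\hat\Phi(l)\cdot\eta}\qquad\text{for } l=\mathbf e_i,\ 2\mathbf e_i,
\end{equation}
where the denominators do not vanish near $P_0$. This determines $a$, which we lift continuously to $\R^n$.

\subsection{Dependence on $\eta$ and $\xi$}

When $\eta$ moves on a line of $V$, the ratios (\ref{transl}) are rational functions of degree at most one. The ratio at $2\mathbf e_i$ is the square of the ratio at $\mathbf e_i$, so both are constant. Hence $a$ does not depend on $\eta$. Since $\Phi\cdot c=\Phi'\cdot c=0$, we obtain
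$$
\Phi'=\Phi(\cdot+a)+b,
$$
where $a,b\in\R^n$ are at least $C^2$ in $\xi$. Define the diffeomorphism $\Psi$ by $T\circ\Psi=T'+a$. Then
\begin{equation}\label{Psi}
\Psi(\theta')=\theta'+a+t\,\omega,\qquad t=\rho'-\rho\circ\Psi,
\end{equation}
and the last identity becomes
\begin{equation}\label{Delta}
\Delta\,\xi=b,\qquad\text{where }\ \Delta=\sigma'-\sigma\circ\Psi-t\bar A .
\end{equation}

\begin{lem}\label{const}
For $(\omega,\xi)$ near $(\omega_0,\xi_0)$ and $z\in V$, the vector $\Delta z$ does not depend on $\theta'$.
\end{lem}

\begin{proof}
By continuity we can assume that $\omega\in\mD_0$. We have $\Delta(z,c)=0$ by (\ref{id2}), so it is enough to consider $\Delta$ on $V\times V$. Let $\xi$ move with a constant velocity $\eta\in V$, and denote by dots the derivatives at fixed $\theta'$. With $Y=\dot a+\dot t\omega$, we have
$$
-\dot\Delta=\dot a\cdot\nabla\sigma+\dot tA,\qquad -\ddot\Delta=\nabla^2\sigma(Y,Y)+\ddot a\cdot\nabla\sigma+\ddot tA,
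$$
where $\sigma$ and $A$ are evaluated at $\theta=\Psi(\theta')$. Differentiating (\ref{Delta}) gives
$$
\dot\Delta\xi+\Delta\eta=\dot b,\qquad \ddot\Delta\xi+2\dot\Delta\eta=\ddot b .
$$
Since $\Delta$ is symmetric, the first equation shows that $\dot\Delta(\xi,\xi)=\dot b\cdot\xi-b\cdot\eta$ is constant. The second one implies (\ref{sys1}) with $M=-\dot\Delta$. By Lemma \ref{over}, $\dot\Delta$ is constant on $V\times V$. The first equation now shows that $\Delta(\eta,\cdot)$ is constant on $V$, and $\eta$ is arbitrary.
\end{proof}

\subsection{Dependence on the frequency}

For every $c$ near $c_0$, set $\omega=\partial\alpha(c)$ and $\bar A=\partial^2\alpha(c)$, and let $\xi,\eta$ be the orthogonal projections of $\xi_0,\eta_0$ on $\omega^\perp$. We use these values in (\ref{defphi}) for both metrics, with $\theta,\sigma$ defined by $W(\cdot,c)$ and $\theta',\sigma'$ by $W'(\cdot,c)$. We define $a(c)$ by the arguments of (\ref{transl}) at $l=\mathbf e_i$, and then $\Psi$, $t$, $\Delta$ as above. We write $\psi=\theta^{-1}\circ\Psi\circ\theta'$ for the map $\Psi$ in the original coordinates.

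These objects are at least $C^3$ in $(x',c)$, and they are the previous ones when $\omega\in\mD$. They satisfy
\begin{align}
\partial_cW(\psi(x'),c)-\partial_cW'(x',c)-t\,\partial\alpha(c)&=a(c),\label{first}\\
\partial^2_cW(\psi(x'),c)-\partial_c^2W'(x',c)-t\,\partial^2\alpha(c)&=\Delta .\label{second}
\end{align}
We differentiate at $c_0$, at fixed $x'$, in a direction $J\in V=\omega_0^\perp$. From now on $\omega=\omega_0$. We denote by $f(J)$ the derivative of $t$, and by $Y(J)$ the derivative of $\psi(x')$, written in the coordinate $\theta$ at $c_0$. Equation (\ref{first}) says that $Y(J)+\Delta J-f(J)\omega$ is constant. By Lemma \ref{const},
$$
Y(J)=f(J)\omega+LJ
$$
with a constant linear map $L$.

Next, the derivative of $\Delta$ is constant on $V\times V$. Indeed, let $D(c)$ be the difference of the values of $\Delta$ at two points $x'$, and let $z(c)$ be the projection of $z\in V$ on $\partial\alpha(c)^\perp$. By Lemma \ref{const}, $D(c)z(c)$ vanishes on a set which contains $c_0$ as a density point. So the derivative of $D(c)(z(c),z(c))$ vanishes at $c_0$. It is equal to $(\partial_JD)(z,z)$, because $D(c_0)z=0$.

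Consider the symmetric trilinear form on $V$
$$
\mathsf C=\partial_c^3W(\psi(x'),c_0)-\partial^3_cW'(x',c_0)-t\,\partial^3\alpha(c_0).
$$
The derivative of (\ref{second}) gives, with a constant $B$,
\begin{equation}\label{Cform}
\mathsf C(J,\cdot,\cdot)=Y(J)\cdot\nabla\sigma+f(J)\bar A+B(J,\cdot,\cdot)=f(J)A+LJ\cdot\nabla\sigma+B(J,\cdot,\cdot).
\end{equation}

Let us compute $\partial_\omega\mathsf C$. We denote by $\nabla'$ the gradient in $\theta'$, and set $\ell=1+\omega\cdot\nabla't=\det D\Psi>0$. By (\ref{Psi}), $\omega\cdot\nabla'=\ell\,\partial_\omega$. For $z\in V$, Lemma \ref{const} says that $\sigma'(z,z)-\sigma(z,z)\circ\Psi-t\bar A(z,z)$ is constant. Hence
\begin{equation}\label{grad}
\nabla'\big(\sigma'(z,z)\big)=\nabla\big(\sigma(z,z)\big)+A(z,z)\nabla't .
\end{equation}
Pairing with $\omega$ gives $A'=\ell A$ on $V\times V$. Since $A(z,c_0)=A'(z,c_0)=0$, we have $A'z=\ell Az$ for $z\in V$. We now use (\ref{id3}) for both metrics. The terms in $\partial^3\alpha$ cancel, and (\ref{grad}) gives
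$$
\ell\,\partial_\omega\mathsf C(z,z,z)=3\ell A\big(z,\nabla(\sigma(z,z))\big)-3A'\big(z,\nabla'(\sigma'(z,z))\big)=-3\ell A(z,z)A(z,\nabla't).
$$
This polynomial identity extends to $z\in V\otimes\C$. Together with (\ref{Cform}), it allows us to apply the second part of Lemma \ref{over}. So $\mathsf C$ is constant, and $A(z,\nabla't)=0$ for all $z\in V$.

This means that $\nabla't$ is parallel to $c_0$. The function $t$ is then constant on the hyperplanes directed by $c_0^\perp$, which are dense in $\T^n$. Hence $t$ is constant, $\Psi$ is a translation, and $\ell=1$. We have $A'z=Az$ for $z\in V$, and $A'c_0=\omega=Ac_0$. So $A'=A\circ\Psi$, and $\psi$ is an isometry from $g'$ to $g$. This ends the proof of Theorem \ref{rec}. \qed

\appendix

\section{Choice of the resonances}

\begin{lem}\label{prim}
Let $n\ge3$, let $\omega,\xi$ be nonzero orthogonal vectors, and let $\Gamma\subset\Z^n$ have three elements. For large $K$ there is $k=k(K)\in\Z^n$ with the following properties: $k/K\to\xi$; $k\cdot\omega$ is bounded; $k+l$ is primitive for $l\in\Gamma$; and, for each fixed $j\ge1$ and $l\in\Z^n$, the greatest common divisor of the entries of $jk+l$ is at most $K^{0.01}$ for large $K$.
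\end{lem}

\begin{proof}
We can assume that $\omega_n\ne0$. Let $R$ be a multiple of $100!$ with $R=K^{3/4}+O(1)$. Choose $(k_1,\dots,k_{n-1})$ at random in a cube of $R^{n-1}$ lattice points at bounded distance from $K(\xi_1,\dots,\xi_{n-1})$. Then choose $k_n$ at random among the $100!$ consecutive integers which follow the real solution of $k\cdot\omega=0$. The first two properties always hold.

The probability that $d$ divides $jk+l$ is at most $(j/d+1/R)^2$. It is exactly $d^{-n}$ if $j=1$ and $d\le100$. For $j,|l|\le\log K$, only the values $d\le CK\log K$ can occur. So the probability that $jk+l$ has a divisor $d>d_0$ is at most $2j^2/\lfloor d_0\rfloor+CK^{-1/2}\log K$.

The third property thus fails with probability at most
$$
3\Big(\sum_{d\ge2}d^{-3}+0.02\Big)+o(1)<0.7 .
$$
Taking $d_0=K^{0.01}$, we see that the last bound holds for all $j,|l|\le\log K$ with probability tending to $1$.
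\end{proof}

\begin{lem}\label{freq}
Let $\omega\in\mD$, let $q\in\Z^n$ satisfy $0<|q|\le CK$, and let $\omega^*\in q^\perp$ satisfy $|\omega^*-\omega|\le C/K$. For large $K$, there is $\omega_K$ satisfying (\ref{res}) at distance at most $K^{-2}$ from $\omega^*$.
\end{lem}

\begin{proof}
Consider the ball of $q^\perp$ of center $\omega^*$ and radius $K^{-2}$. If $0<|l|\le K^{1/(n+2)}$, all its points $\nu$ satisfy $|l\cdot\nu|\ge2\gamma|l|^{-n}-C|l|/K\ge\gamma|l|^{-n}$. Any $l\in\Z^n\setminus\R q$ has a projection on $q^\perp$ of length at least $1/|q|$. So it excludes a proportion at most $CK^3|l|^{-7n}$ of the ball. The sum over $|l|>K^{1/(n+2)}$ is $O(K^{3-6n/(n+2)})$, which tends to $0$.
\end{proof}

\section{Phases and triple products}

It is classical that the triple products of non-vanishing Fourier coefficients determine a function up to translation, see \cite{AK}. Here only their imaginary parts are known.

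\begin{lem}\label{phase}
Let $\varphi,\varphi'$ be real continuous functions on $\T^n$, $n\ge3$. Assume that $\varphi$ satisfies Hypothesis \ref{H}, and that (\ref{triple}) holds for all linearly independent $l,m$. Then, up to an additive constant, $\varphi'$ is a translate of exactly one of the functions $\varphi(\vartheta)$ and $-\varphi(-\vartheta)$.
\end{lem}

\begin{proof}
To a nondegenerate lattice triangle $(v_0,v_1,v_2)$ we associate the argument $\tau$ of $z_{v_1-v_0}z_{v_2-v_1}z_{v_0-v_2}$, and likewise $\tau'$. By (\ref{triple}), $\sin\tau'=\sin\tau$. So $\tau'=\tau$ or $\tau'=\pi-\tau$ modulo $2\pi$, and Hypothesis \ref{H} excludes that both hold. We give the triangle the sign $+1$ or $-1$ accordingly.

The four oriented faces of a nondegenerate tetrahedron satisfy $\sum\tau'_i=0$ modulo $2\pi$. If $\epsilon_i$ are their signs, then $\sum\epsilon_i\tau_i\in\pi\Z$. In this sum, the edge common to the faces $i$ and $j$ contributes its argument with the coefficient $\pm(\epsilon_i-\epsilon_j)$. The six edges are pairwise non-parallel, so Hypothesis \ref{H} implies that the four signs are equal.

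Hence two triangles with a common edge have the same sign. If they are coplanar, we see this by comparing both with a third triangle outside their plane. Any two triangles can be joined by changing one vertex at a time, so all the signs are equal. Replacing $\varphi$ by $-\varphi(-\vartheta)$ changes $z_l$ into $-\bar z_l$ and $\tau$ into $\pi-\tau$. Thus all the signs are $+1$ for exactly one of these two functions, and we can assume that it is $\varphi$.

Then $\chi(l)=z'_l/z_l$ has modulus one, $\chi(-l)=\overline{\chi(l)}$, and $\chi(l+m)=\chi(l)\chi(m)$ for independent $l,m$. If $l,m,l+m$ are nonzero and parallel, take $e$ not parallel to them. Then
$$
\chi(l+m)\chi(e)=\chi(l+m+e)=\chi(l)\chi(m+e)=\chi(l)\chi(m)\chi(e).
$$
So $\chi$ extends to a character of $\Z^n$, and $\chi(l)=e^{il\cdot a}$ for some $a$.
\end{proof}

\end{document}
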